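\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ent}{\mathsf H}
\newcommand{\col}{\operatorname{col}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Polynomial density of geodesic planes]{Polynomial density of geodesic planes in hyperbolic $3$-manifolds with Fuchsian ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an effective form, with a polynomial rate, of the theorem of McMullen, Mohammadi, and Oh on density of geodesic planes in convex cocompact hyperbolic $3$-manifolds whose core has totally geodesic boundary. We also show that closed planes become dense polynomially fast in their area.

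The proof combines a reversible random walk inside each plane, a discretized projection theorem, and a spectral gap on the space of planes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Geodesic planes in a hyperbolic $3$-manifold $M$ are a basic test case for the rigidity of orbits in homogeneous spaces. If $M$ has finite volume, every plane is closed or dense, by Ratner~\cite{Ra} and Shah~\cite{Sh}. In infinite volume this dichotomy can fail. McMullen, Mohammadi, and Oh~\cite{MMO1} proved that it survives for planes meeting the interior of the convex core, provided the core is compact and has totally geodesic boundary. Their theorem has been extended to other acylindrical manifolds~\cite{MMO2,BO} and to higher dimensions~\cite{LO}. These proofs use minimal sets and give no rate.

In finite volume, polynomial rates are available. Lindenstrauss and Mohammadi~\cite{LM} proved polynomial density for planes in arithmetic manifolds, and for closed planes in every manifold of finite volume. Equidistribution was obtained in~\cite{LMW}, and for random walks in~\cite{BH}. In infinite volume the closest quantitative result we know is the isolation theorem of Mohammadi and Oh~\cite{MO}, which bounds from below the distance between closed planes. To our knowledge no rate of density was known there. The difficulty is that almost every geodesic ray in a plane leaves the core for good. The rays that stay form a Cantor set which varies with the plane, and the space of frames has infinite Haar measure.

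Here we obtain polynomial rates in the setting of~\cite{MMO1}. Throughout, $M=\Gamma\backslash\HH^3$ is an orientable hyperbolic manifold whose convex core is compact, has nonempty interior, and has nonempty totally geodesic boundary. Let $Z\subset\HH^3$ be the preimage of the core.

Let $\cG$ be the bundle of oriented tangent $2$-planes of $M$, with a fixed locally homogeneous metric. Each $x\in\cG$ is tangent to a unique immersed geodesic plane. We write $\mathbb D(x,r)\subset\cG$ for the set of tangent planes along its disc of radius $r$ about $x$. Let $\cG^*$ be the open set of those $x$ whose plane meets the interior of the core. A set is \emph{$\rho$-dense in} $\Omega$ if it comes within $\rho$ of every point of $\Omega$. Some compact $\Omega\subset\cG^*$ projects onto a set containing the core, so the results below include density in the whole core.

\begin{thm}\label{thm:main}
There are $A,\kappa>0$, depending only on $M$, with the following property. Let $\Omega\subset\cG^*$ be compact, let $0<\delta<1$, and let $T$ be large in terms of $M,\Omega,\delta$. Then every $x\in\Omega$ satisfies one of the following.
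\begin{enumerate}
\item $\mathbb D(x,A\log T)$ is $T^{-\kappa\delta}$-dense in $\Omega$.
\item Some $x'$ with $d(x,x')\le T^{-1}$ lifts to a pointed plane $(z',P')$ in $\HH^3$ which is preserved by two non-commuting elements $\gamma_1,\gamma_2\in\Gamma$ with $d(z',\gamma_iz')\le\delta\log T$.
\end{enumerate}
\end{thm}

The disc in (1) has area about $T^A$, so the rate is polynomial in the area. The double of the core along its boundary is a closed hyperbolic manifold. When it is arithmetic, the second alternative produces a closed plane. Here a plane $P$ is \emph{closed} if its $\Gamma$-translates form a locally finite family. We put
\[
\mathsf a(P)=\operatorname{area}\bigl(\Gamma_P\backslash(P\cap Z)\bigr),
\]
where $\Gamma_P$ is the stabilizer of the oriented plane.

\begin{thm}\label{thm:arith}
If the double of the core is arithmetic, then Theorem~\ref{thm:main} holds with (2) replaced by: some $x'$ with $d(x,x')\le T^{-1}$ is tangent to a closed plane $P'$ with $\mathsf a(P')\le T^\delta$.
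\end{thm}

By local rigidity applied to the double, $\Gamma$ is conjugate to a group of matrices with algebraic entries~\cite[Ch.~3]{MR}. We fix such coordinates.

\begin{cor}\label{cor}
Say that the plane of $x\in\cG^*$ \emph{fills exponentially} if there is $c>0$ such that, for every compact $\Omega\subset\cG^*$, the set $\mathbb D(x,r)$ is $e^{-cr}$-dense in $\Omega$ for all large $r$. Among planes meeting the interior of $Z$, this holds outside a set of Hausdorff dimension zero. It holds for every such plane that is defined over $\overline{\mathbb Q}$ and has abelian stabilizer.
\end{cor}

We do not treat acylindrical manifolds with bent core boundary. The exponents are not explicit, since the spectral gap is obtained by compactness.

The argument has three stages: positive dimension, a bootstrap, and a spectral gap. This is the scheme of~\cite{BG,BFLM,LM,BH}. The bootstrap is a local version of the multislicing argument of B\'enard and He~\cite{BH}; see also~\cite{BZ}. The use of symbol calculus to get a spectral gap from expansion of covectors is due to DeWitt and Dolgopyat~\cite{DD}; see~\cite{DDZ} for ergodicity in their setting. In those two papers the random maps are globally defined and chosen independently of the point. Here the moves that keep a plane in the core depend on the plane, and a careless choice could merge different sheets and destroy dimension. We choose the moves \emph{reversibly}, which prevents this.

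\subsection*{The main proposition}
We use the hyperboloid model in $\R^{3,1}$, with Lorentz form $\ip{\cdot}{\cdot}$ and $\Gamma\subset\mathrm{SO}(3,1)^\circ$. Oriented planes are parametrized by the $3$-manifold $\cP=\{p:\ip pp=1\}$, with $P_p=p^\perp\cap\HH^3$. Each $z\in\HH^3$ defines a Euclidean norm $\|v\|_z^2=\ip vv+2\ip vz^2$.

In \S\ref{sec:not} we fix a small $\eps_0>0$ and a $\Gamma$-invariant net $\cN$ in the interior of $Z$, with a finite set $\cN_0$ of orbit representatives. A \emph{sheet} is a $\Gamma$-orbit of pairs $(o,p)\in\cN\times\cP$ with $d(o,P_p)\le2\eps_0$. The space of sheets is
\[
\cS=\bigsqcup_{o\in\cN_0}\cS_o,\qquad \cS_o=\{p\in\cP:d(o,P_p)\le2\eps_0\}.
\]
We measure distances in $\cS_o$ by $\|\cdot\|_o$, and put different pieces at distance $1$. A \emph{target} is a pair $(o_*,p_*)\in\cN\times\cP$ with $d(o_*,P_{p_*})\le\eps_0$.

\begin{prop}[Main Proposition]\label{prop:main}
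There are $A_1,\kappa_1>0$ depending only on $M$ such that the following holds for $D\ge1$ and $N\ge N_0(M,D)$. Let $\cF\subset\cS$ consist of $N$ sheets at mutual distances at least $N^{-D}$. For every target $(o_*,p_*)$ there are $(o,p)\in\cF$ and $\gamma\in\Gamma$ with
\[
d(\gamma o,o_*)\le A_1D\log N,\qquad \|\gamma p-p_*\|_{o_*}\le N^{-\kappa_1}.
\]
\end{prop}

Its proof is completed in \S\ref{sec:proof}. It uses the random walk of \S\ref{sec:walk} and has three steps.
\begin{enumerate}
\item An inequality of Margulis type turns the separation of $\cF$ into positive dimension on a range of scales (\S\ref{sec:marg}).
\item A projection theorem raises the dimension by a fixed amount at each application, until it is close to $3$ (\S\ref{sec:proj}).
\item A spectral gap shows that a set of dimension close to $3$ soon passes near every target (\S\ref{sec:gap}).
\end{enumerate}
For Theorem~\ref{thm:main}, the set $\cF$ is supplied by a closing lemma (\S\ref{sec:closing}).

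\subsection*{Closed planes}
The sheets of a closed plane are always polynomially separated. This gives the following result, in which no arithmeticity is assumed.

\begin{thm}\label{thm:closed}
There is $\kappa>0$ depending only on $M$ such that, for every compact $\Omega\subset\cG^*$, the tangent planes of any closed plane $P$ meeting the interior of $Z$ are $C\,\mathsf a(P)^{-\kappa}$-dense in $\Omega$. Here $C$ depends on $M$ and $\Omega$.
\end{thm}

\section{Notation and preliminaries}\label{sec:not}
The constants $c,C>0$ and those implied by $\ll$ and $O(\cdot)$ depend only on $M$, unless stated otherwise. For a subset $E$ of $\cS$ or of a Euclidean space, $|E|_r$ is the least number of balls of radius $r$ needed to cover $E$. We have
\begin{equation}\label{eq:norms}
\begin{gathered}
\sinh d(z,P_p)=|\ip zp|,\qquad |\ip vw|\le\|v\|_z\|w\|_z,\\
\|v\|_{z'}\le e^{d(z,z')}\|v\|_z.
\end{gathered}
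\end{equation}

The group $\Gamma$ is torsion free and convex cocompact. So its abelian subgroups are cyclic, and a cyclic subgroup has $O(1+r)$ elements moving a given point by at most $r$. The subgroup of $\mathrm{SO}(3,1)^\circ$ fixing two independent vectors $p,p'\in\cP$ is a one-parameter group. Hence the subgroup of $\Gamma$ fixing both is cyclic.

\subsection*{The net}
The complement of $Z$ is a union of open half-spaces $W_j=\{z:\ip z{f_j}<0\}$, with $f_j\in\cP$. Since the core is compact, there is $0<\eta<1/10$ such that the $W_j$ are at mutual distance at least $10\eta$. Put
\[
Z'=\{z:d(z,W_j)\ge2\eta\text{ for all }j\},\qquad \eps_0=\eta/100.
\]
Fix a $\Gamma$-invariant set $\cN\subset Z'$, with finitely many orbits, which is $\eps_0/2$-dense in $Z'$. For $p\in\cP$ let
\[
V(p)=\{o\in\cN:d(o,P_p)\le3\eps_0\},\qquad V_0(p)=\{o\in\cN:d(o,P_p)\le\eps_0\}.
\]
When $p$ is understood, $\bar o$ is the nearest point to $o$ in $P_p$.

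\begin{lemma}\label{lem:semi}
Let $y\in P_p$ lie in $Z$ at distance at least $a>0$ from $\partial Z$, and suppose $\cosh r>\sinh(2\eta)/\sinh a$. Then every semicircle in $P_p$ with centre $y$ and radius $r$ meets $Z'$.
\end{lemma}
\begin{proof}
Otherwise the semicircle is covered by the disjoint open sets $\{d(\cdot,W_j)<2\eta\}$, so it lies in one of them. Its endpoints $y_\pm$ then satisfy $\ip{y_\pm}{f_j}<\sinh2\eta$. As $y=(y_++y_-)/(2\cosh r)$, we get $\ip y{f_j}<\sinh a$, a contradiction.
\end{proof}

Lemma~\ref{lem:semi} and compactness have the following consequence. For compact $\Omega\subset\cG^*$, every lift $(z,P_p)$ of a point of $\Omega$ has some $o\in V_0(p)$ with $d(z,o)=O_\Omega(1)$. Moreover, if $\|p'-p\|_o\le\rho$ is small, then $P_{p'}$ has a tangent plane within $O_\Omega(\rho)$ of $(z,P_p)$. Thus approximating all targets gives density in $\Omega$.

\begin{lemma}\label{lem:surround}
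There is $R\ge1$ with the following property. If $o\in V(p)$, then every closed half-plane of $P_p$ which meets the disc $B(\bar o,\eta/4)$ contains $\bar o'$ for some $o'\in V_0(p)$ with $0<d(o,o')\le R$.
\end{lemma}
\begin{proof}
The given half-plane contains a smaller one, at distance at least $\eta/4$ from its complement, whose boundary passes through a point $y$ with $d(y,\bar o)=\eta/2$. Apply Lemma~\ref{lem:semi} with $a=\eta/2$ and a fixed $r\ge2$ to the semicircle about $y$ in the smaller half-plane. Take $o'\in\cN$ within $\eps_0/2$ of the resulting point of $Z'$.
\end{proof}

Call distinct $o,o'\in\cN$ \emph{adjacent} if $d(o,o')\le R$. We enlarge $R$ so that this graph is connected, which is possible because $Z$ is convex and lies within bounded distance of $\cN$. Let $K$ be twice the maximal degree.

\subsection*{Linear functionals}
Let $z\in P_p$, and let $e_\theta$ be the unit tangent vectors to $P_p$ at $z$, parametrized by angle. Put
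\[
\xi_\theta=z+e_\theta,\qquad L_\theta(v)=\ip v{\xi_\theta},\qquad L'_\theta(v)=\ip v{e_{\theta+\pi/2}}.
\]
These functionals depend only on the component of $v$ in $p^\perp$. On $p^\perp$, the common kernel of $L_\theta$ and $L'_\theta$ is $\R\xi_\theta$.

Let $z'=z\cosh t+e_\theta\sinh t$. Then $e^t\xi_\theta$ is the sum of $z'$ and a unit tangent vector at $z'$, and $e_{\theta+\pi/2}$ is also a unit tangent vector at $z'$. Therefore
\begin{equation}\label{eq:L}
e^t|L_\theta(v)|+|L'_\theta(v)|\ll\|v\|_{z'}\qquad(v\in\R^{3,1}).
\end{equation}
For $0\ne v\in p^\perp$, the function $\theta\mapsto L_\theta(v)$ is a trigonometric polynomial of degree one with coefficients of total size $\asymp\|v\|_z$. Hence
\begin{equation}\label{eq:arcs}
\{\theta:|L_\theta(v)|\le\rho\|v\|_z\}\text{ lies in $O(1)$ arcs of length $O(\sqrt\rho)$.}
\end{equation}

\section{A reversible random walk}\label{sec:walk}
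Let $\chi(o,p)\in[0,1]$ be a function of $\ip op$ with smooth square root. We require that it equal $1$ when $d(o,P_p)\le\eps_0$, and that it be positive exactly when $d(o,P_p)<2\eps_0$. For each $p$ define a Markov kernel on $\cN$ by
\[
k_p(o,o')=\chi(o',p)/K\quad\text{for $o'$ adjacent to $o$},
\]
the remaining probability being assigned to $o'=o$. We write $k_p^n$ for its powers and $(o_n)$ for the walk.

The kernel is reversible with respect to $\chi(\cdot,p)$. Started in $V(p)$, the walk stays in $V(p)$. There its holding probability lies in $[1/2,1-1/K]$, by Lemma~\ref{lem:surround}.

By \eqref{eq:norms} there is $C_1\ge R+1$ such that, for $n\ge1$, at most $e^{C_1n}$ points of $\cN$ lie within $nR$ of a given one, and
\begin{equation}\label{eq:lip}
|k_p^n(o,o')-k_{p'}^n(o,o')|\le e^{C_1n}\|p-p'\|_o.
\end{equation}

The kernels are $\Gamma$-equivariant, so they define a Markov operator $\Pi$ on $\cS$. We identify a measure $\nu$ on $\cS$ with the equivariant family $(\nu_o)_{o\in\cN}$ of measures on $\cP$. Then
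\[
d(\nu\Pi^n)_{o'}(p)=\sum_ok_p^n(o,o')\,d\nu_o(p).
\]
We often \emph{unfold}: a $\Gamma$-invariant function of $(o,o')$ has the same sum over $\cN_0\times\cN$ as over $\cN\times\cN_0$.

\begin{lemma}\label{lem:kernel}
For $o\in V(p)$ and $o'\in\cN$:
\begin{enumerate}
\item $k_p^n(o,o')\ll e^{-cn}$;
\item $\sum_{o''\in V(p)}k_p^n(o'',o')\ll1$, uniformly in $n$;
\item for large $n$, the walk from $o$ has $\chi(o_n,p)\ge1/(2K)$ with probability at least $1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F\subset V_0(p)$ be finite, and let $\Sigma\subset P_p$ be the convex hull of its projection. Call $o\in F$ \emph{inner} if all its neighbours in $V_0(p)$ belong to $F$. By Lemma~\ref{lem:surround}, $\Sigma$ contains $B(\bar o,\eta/4)$ for every inner $o$. These discs have bounded overlap, and the vertices of $\Sigma$ come from points that are not inner. A hyperbolic polygon has area at most $\pi$ times its number of vertices. So a fixed proportion of $F$ is not inner.

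By the Cheeger inequality for graphs~\cite{Do}, every finitely supported $f$ on $V_0(p)$ satisfies $\sum f^2\ll\sum(f(o)-f(o'))^2$, the second sum being over edges in $V_0(p)$. Every other $o$ with $\chi(o,p)>0$ has a neighbour $o'\in V_0(p)$, and
\[
\chi(o,p)f(o)^2\le2\chi(o,p)(f(o)-f(o'))^2+2f(o')^2.
\]
Thus the Dirichlet form of $k_p$ dominates the squared norm of $\ell^2(\chi)$, uniformly in $p$. As the walk is lazy, $k_p$ has norm at most $e^{-c}$ on $\ell^2(\chi)$. In particular $\chi(o,p)k_p^n(o,o')\le e^{-cn}$.

Put $u=1-1/K$. Decomposing at the first move gives
\[
k_p^n(o,o')\le u^n1_{o=o'}+\sum_{j<n}\frac{u^j}K\sum_{o''\text{ adjacent to }o}\chi(o'',p)k_p^{n-j-1}(o'',o').
\]
This proves (1). Summing over $o\in V(p)$, and using the invariance of $\chi$, proves (2). Decomposing at the last move gives $\Prob(\chi(o_n,p)<a)\le u^n+Ka/2$, which proves (3).
\end{proof}

Let $(t_n,\theta_n)$ be the polar coordinates of $\bar o_n$ in $P_p$ about $\bar o$.

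\begin{lemma}\label{lem:dir}
There are $\lambda,\kappa_0>0$ such that, for $o\in V(p)$ and every arc $I$ of length $\rho\le1$,
\[
\Prob(t_n\le\lambda n)\ll e^{-\lambda n},\qquad
\Prob\bigl(\theta_n\in I,\ t_n\ge\log(1/\rho)\bigr)\ll\rho^{\kappa_0}.
\]
\end{lemma}
\begin{proof}
There are $O(e^{t})$ points of $V(p)$ within distance $t$ of $\bar o$. The first bound therefore follows from Lemma~\ref{lem:kernel}(1).

For the second we may assume that $\rho$ is small. The event places $\bar o_n$ in a fixed half-plane at distance at least $\log(1/\rho)-C$ from $\bar o$. So the projected walk passes within $R$ of its boundary geodesic. For each integer $j$, there are $O(1)$ points of $V(p)$ near this geodesic at distance $j+O(1)$ from $\bar o$, and there are none unless $j\ge\log(1/\rho)-C$. Each is visited with probability $\ll\sum_{n\ge j/R-C}e^{-cn}$. Now sum over $j$.
\end{proof}

\begin{lemma}\label{lem:exp}
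There are $\lambda_1,r_1>0$ such that the following holds for $o\in V(p)$. Let $v\ne0$, and suppose either that $v\in p^\perp$, or that $v=p'-p$ with $p'\in\cP$ and $\|v\|_o\le r_1$. Then
\[
\Prob\bigl(\|v\|_{o_n}\le e^{\lambda_1n}\|v\|_o\bigr)\ll e^{-\lambda_1n}.
\]
\end{lemma}
\begin{proof}
In the second case $\ip vp=-\ip vv/2$. So in both cases the component of $v$ in $p^\perp$ has norm $\gg\|v\|_o$. By \eqref{eq:arcs} and Lemma~\ref{lem:dir}, outside an event of probability $O(e^{-cn})$ we have $t_n\ge\lambda n$ and $|L_{\theta_n}(v)|\gg e^{-\lambda n/2}\|v\|_o$. Now use \eqref{eq:L}.
\end{proof}

\section{From large dimension to density}\label{sec:gap}
Let $dp$ be an invariant volume on $\cP$, and let $m$ be the finite measure on $\cS$ with $m_o=\chi(o,p)\,dp$. By reversibility, unfolding and laziness, $\Pi$ is self-adjoint on $L^2(m)$ and $0\le\Pi\le1$.

\begin{prop}\label{prop:gap}
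There is $g>0$ such that $\Pi$ has norm at most $e^{-g}$ on the orthogonal complement of the constants in $L^2(m)$.
\end{prop}

We use the sharp G\aa rding inequality~\cite[Thm.~18.1.14]{Ho} in the following local form. Let $\mathsf T$ be a pseudodifferential operator of order $\sigma$ whose principal symbol is nonnegative near a compact set. Then $\operatorname{Re}\ip{\mathsf Tu}u\ge-C\|u\|^2_{H^{(\sigma-1)/2}}$ for smooth $u$ supported in that set, with $C$ uniform over bounded families of symbols. In this section brackets between functions denote $L^2$ products.

\begin{proof}
By Lemma~\ref{lem:exp} we can fix $n$ such that
\begin{equation}\label{eq:eighth}
\Prob\bigl(\|v\|_{o_n}\le2\|v\|_o\bigr)\le1/8\qquad(o\in V(p),\ 0\ne v\in p^\perp).
\end{equation}
For a path $w=(o_0,\dots,o_n)$, let $\bar w$ be its reversal and $k_w(p)$ its probability. The function $\sqrt{k_w}$ is smooth, and $\chi(o_0,\cdot)k_w=\chi(o_n,\cdot)k_{\bar w}$.

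\subsubsection*{A symbol inequality}
Identify $T^*_p\cP$ with $p^\perp$ by the Lorentz form. Let $\vartheta$ be a smooth function with values in $[0,1]$, equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$. For a positive nondecreasing function $\psi$, put
\[
a_w(p,v)=\psi(\|v\|_{o_0})\,\vartheta\bigl(\|v\|_{o_n}/\|v\|_{o_0}\bigr).
\]
Then $a_{\bar w}$ vanishes unless $\|v\|_{o_n}<\|v\|_{o_0}$, and in that case it is at most $\psi(\|v\|_{o_0})$. So \eqref{eq:eighth} gives
\begin{equation}\label{eq:symbol}
\sum_{w:\,o_0=o}k_w(p)\,(a_w-a_{\bar w})(p,v)\ge\tfrac34\psi(\|v\|_o)
\end{equation}
for all $p$ in a neighbourhood of $\cS_o$.

We will take $\psi=1$ or $\psi(x)=x/(1+\eps x)$ with $\eps>0$. Cut off $a_w$ near $v=0$ and quantize it to a properly supported operator $\mathsf A_w$ of order $0$. We do this for one path in each $\Gamma$-orbit and transport the result by $\Gamma$.

For $\varphi\in L^2(m)$ put $u_o=\sqrt{\chi(o,\cdot)}\,\varphi(o,\cdot)$ and $u_w=\sqrt{k_w}\,u_{o_0}$. Consider
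\[
J(\varphi)=\operatorname{Re}\sum_{w\bmod\Gamma}\ip{(\mathsf A_w-\mathsf A_{\bar w})u_w}{u_w}
=\operatorname{Re}\sum_{o\in\cN_0}\ip{\mathsf T_ou_o}{u_o},
\]
where the principal symbol of $\mathsf T_o$ is the left side of \eqref{eq:symbol}. Replacing $w$ by $\bar w$ in the second term gives
\begin{equation}\label{eq:J}
J(\varphi)=\operatorname{Re}\sum_{w\bmod\Gamma}\bigl(\ip{\mathsf A_wu_w}{u_w}-\ip{\mathsf A_wu_{\bar w}}{u_{\bar w}}\bigr).
\end{equation}
By reversibility,
\begin{equation}\label{eq:dirichlet}
\sum_{w\bmod\Gamma}\|u_w-u_{\bar w}\|^2=2\ip{(1-\Pi^n)\varphi}\varphi\le2n\ip{(1-\Pi)\varphi}\varphi.
\end{equation}

\subsubsection*{Invariant functions are constant}
Suppose $\Pi\varphi=\varphi$. Then for adjacent $o,o'$ we have $\varphi(o,p)=\varphi(o',p)$ almost everywhere on the set where both weights are positive. The same holds for the indicators of level sets, so we may assume $\varphi$ takes values in $\{0,1\}$.

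Take $\psi(x)=x/(1+\eps x)$. Then $J(\varphi)=0$ by \eqref{eq:J} and \eqref{eq:dirichlet}. The symbols form a bounded family of order $1$ as $\eps\to0$. Let $\mathsf B_{o,\eps}$ quantize $\psi(\|v\|_o)^{1/2}$. Apply the G\aa rding inequality to $\mathsf T_o-\frac12\mathsf B_{o,\eps}^*\mathsf B_{o,\eps}$; this operator is locally bounded on $L^2$, so the inequality extends to $u_o$. We get
\[
\sum_{o\in\cN_0}\|\mathsf B_{o,\eps}u_o\|^2\ll\|\varphi\|^2
\]
uniformly in $\eps$. The limit $\mathsf B_{o,0}$ is elliptic of order $1/2$, so $u_o\in H^{1/2}$.

An integer-valued function that is locally in $H^{1/2}$ on a connected open set is constant~\cite{Br}. The set $\{p:\chi(o,p)>0\}$ is connected, so $\varphi(o,\cdot)$ is constant on it. These sets overlap for adjacent points, and $\cN$ is a connected graph. Hence $\varphi$ is constant.

\subsubsection*{Conclusion}
If the proposition fails, there are unit vectors $\varphi_i\perp1$ with $\ip{(1-\Pi)\varphi_i}{\varphi_i}\to0$. Any weak limit is invariant and orthogonal to $1$, so $\varphi_i\rightharpoonup0$.

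Take $\psi=1$. By \eqref{eq:J} and \eqref{eq:dirichlet}, $J(\varphi_i)\to0$. On the other hand, the G\aa rding inequality gives
\[
J(\varphi_i)\ge\tfrac12-C\sum_{o\in\cN_0}\|u_{i,o}\|^2_{H^{-1/2}}.
\]
The last sum tends to $0$ by Rellich's theorem. This is a contradiction.
\end{proof}

Put $\eps_*=\min\{1/2,\ g/(10R)\}$.

\begin{prop}\label{prop:end}
Let $b$ be small. Let $E\subset\cS$ satisfy $|E|_b\ge b^{-3+\eps_*}$, with $\chi\ge1/(2K)$ on $E$. For every target $(o_*,p_*)$ there are $(o,p)\in E$ and $\gamma\in\Gamma$ with
\[
d(\gamma o,o_*)\le\log(1/b),\qquad\|\gamma p-p_*\|_{o_*}\le2b^{\eps_*}.
\]
\end{prop}
\begin{proof}
Let $E'$ be the $b$-neighbourhood of $E$, and let $B$ be the ball of radius $b^{\eps_*}$ about the target. Then $m(E')\gg b^{\eps_*}$ and $m(B)\gg b^{3\eps_*}$. For $n=\lceil3\eps_*g^{-1}\log(1/b)\rceil$, Proposition~\ref{prop:gap} gives $\ip{\Pi^n1_B}{1_{E'}}>0$.

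So there are $(o,p')\in E'$ and $\gamma$ with $d(\gamma o,o_*)\le nR$ and $\|\gamma p'-p_*\|_{o_*}\le b^{\eps_*}$. Choose $(o,p)\in E$ with $\|p-p'\|_o\le b$. Since $nR\le\frac12\log(1/b)$, the bound \eqref{eq:norms} gives $\|\gamma p-\gamma p'\|_{o_*}\le b^{1/2}$.
\end{proof}

\section{A projection theorem and the dimension increment}\label{sec:proj}
A probability measure $\nu$ on $\cS$ is \emph{$(\alpha,\omega)$-spread at scale $r$} if $\nu(E)\le r^\omega$ for every Borel set $E$ with $|E|_r\le r^{-\alpha}$. Put $C_2=100C_1$.

\begin{prop}\label{prop:inc}
Let $0<\alpha_-<\alpha_+<3$. There is $\eps>0$ such that for every $\omega>0$ there are $\omega',b_0>0$ with the following property. Let $\alpha\in[\alpha_-,\alpha_+]$, $b\le b_0$, $\ell=\log(1/b)$ and $\ell/(2C_2)\le n\le\ell/C_2$. If $\nu$ is $(\alpha,\omega)$-spread at all scales in $[b^2,b^{1/2}]$, then $\nu\Pi^n$ is $(\alpha+\eps,\omega')$-spread at scale $b$.
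\end{prop}

The gain comes from Bourgain's projection theorem~\cite{Bo}, in the form given by He~\cite[Thm.~1]{He}.

\begin{thm}\label{thm:proj}
For $0<\alpha<3$ and $\beta>0$ there is $\eps_1>0$ such that the following holds for small $h$. Let $E$ be a subset of the unit ball of $\R^3$, and let $\mu$ be a probability measure on unit vectors. Suppose that $|E|_h\ge h^{-\alpha+\eps_1}$, and that for all $\rho\ge h$, all $y\in\R^3$ and all unit vectors $v$,
\[
|E\cap B(y,\rho)|_h\le h^{-\eps_1}\rho^\beta|E|_h,\qquad\mu\{e:|e\cdot v|\le\rho\}\le h^{-\eps_1}\rho^\beta.
\]
Then, for all $e$ outside a set of $\mu$-measure at most $h^{\eps_1}$, every $E'\subset E$ with $|E'|_h\ge h^{\eps_1}|E|_h$ satisfies $|e\cdot E'|_h\ge h^{-\alpha/3-\eps_1}$.
\end{thm}

The statement for $(\alpha,\eps_1)$ implies the one for $(\alpha',\eps_1/4)$ when $|\alpha'-\alpha|\le\eps_1/4$. So $\eps_1$ can be chosen uniformly for $\alpha\in[\alpha_-,\alpha_+]$.

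\begin{proof}[Proof of Proposition~\ref{prop:inc}]
Take $\eps_1$ for $\beta=\min\{\alpha_-,\kappa_0/2\}$. Put
\[
I=\lceil12/\eps_1\rceil,\qquad\eps=\eps_1\lambda/(100C_2).
\]
We take $\omega'$ small in terms of these and of $\omega$, and then take $b$ small. Implied constants do not depend on $\omega'$. We write $\Ent$ for Shannon entropy.

Suppose, for a contradiction, that $|B|_b\le b^{-\alpha-\eps}$ and $\nu\Pi^n(B)>b^{\omega'}$. Lift $B$ to an equivariant family $(B_{o'})$, and lift a minimal cover of $B$ to covers of the $B_{o'}$ by $\|\cdot\|_{o'}$-balls of radius $b$.

\subsubsection*{Regularizing}
By Lemma~\ref{lem:dir}, paths with $d(o,o_n)<\lambda n/2$ have probability $O(b^c)$. By pigeonholing we find $o\in\cN_0$, an integer $\tau\in[\lambda n/2-1,Rn]$, and $E_1\subset\cS_o$ with $\nu(E_1)\ge b^{2\omega'}$, such that
\[
\sum_{o'\in U}k_p^n(o,o')1_{B_{o'}}(p)\ge b^{2\omega'}\qquad(p\in E_1).
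\]
Here $U=\{o':\tau\le d(o,o')<\tau+1\}$. Put $h=e^{-\tau}$, so that $b^{1/100}\le h\le b^c$.

We use dyadic cubes in the Euclidean space $(\R^{3,1},\|\cdot\|_o)$. Cubes of \emph{level} $-1$ have side $\asymp b/h$. Cubes of level $j=0,\dots,I$ have side $\asymp bh^{j/I}$.

Pigeonhole the masses of cubes, from the finest level to the coarsest, each time keeping whole cubes. This gives $E\subset E_1$ with $\nu(E)\ge b^{3\omega'}$ such that, at each level, the cubes $Q$ meeting $E$ have positive masses $\nu(E\cap Q)$ which agree within a factor $2$. Let $N_j$ be the number of such cubes of level $j$. Since $\nu$ is spread,
\begin{equation}\label{eq:Nj}
N_{-1}\gg(b/h)^{-\alpha},\qquad N_j\gg(bh^{j/I})^{-\alpha}\quad(0\le j\le I).
\end{equation}

For each cube $Q$ of level $-1$ meeting $E$, choose $p_Q\in E\cap Q$ and put $\mu_Q(o')=k^n_{p_Q}(o,o')1_U(o')$. By \eqref{eq:lip},
\[
\mu_Q\{o':p\in B_{o'}\}\ge b^{3\omega'}\qquad(p\in E\cap Q).
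\]

Now let $p$ be random with law $\nu|_E/\nu(E)$. Let $Q_j$ be its cube of level $j$, and put $Q=Q_{-1}$. Given $p$, choose $o^1,o^2,o^3$ independently from $\mu_Q$ conditioned on $\{o':p\in B_{o'}\}$. Each has conditional law at most $b^{-3\omega'}\mu_Q$. In particular,
\begin{equation}\label{eq:info}
\text{given $Q$ or $Q_0$, the mutual information of $p$ and $(o^1,o^2,o^3)$ is $\le9\omega'\ell$.}
\end{equation}
Let $\zeta$ be the first ball, in the cover of $B_{o^1}$, that contains $p$.

\subsubsection*{An upper bound from reversibility}
Let $n(Q,o')$ be the number of balls in the cover of $B_{o'}$ that meet $E\cap Q$. We claim that
\begin{equation}\label{eq:col}
\sum_Q\sum_{o'}\mu_Q(o')\,n(Q,o')\ll|B|_b.
\end{equation}
Indeed, each such ball has $\|\cdot\|_o$-diameter $O(b/h)$, so it meets $O(1)$ cubes $Q$. Choose, equivariantly, a point $y$ of $B_{o'}$ in each ball. If the ball meets $E\cap Q$, then $o\in V(y)$, and \eqref{eq:lip} gives $k^n_{p_Q}(o,o')\le k^n_y(o,o')+b^{0.9}$. After unfolding, the left side of \eqref{eq:col} is therefore
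\[
\ll\sum_{o'\in\cN_0}\ \sum_y\ \sum_{\substack{o''\in V(y)\\ d(o'',o')\le nR}}\bigl(k_y^n(o'',o')+b^{0.9}\bigr).
\]
Lemma~\ref{lem:kernel}(2) proves the claim. By \eqref{eq:col} and Jensen's inequality,
\begin{equation}\label{eq:upper}
\Ent(\zeta\mid Q,o^1)\le\log|B|_b-\log N_{-1}+O(\omega'\ell).
\end{equation}

\subsubsection*{A lower bound from two projections}
In the plane $P_{p_Q}$, let $\theta^i$ be the direction of $\bar o^i$ seen from $\bar o$. Let $X_i$ be $(L_{\theta^i}(p),L'_{\theta^i}(p))$ rounded to multiples of $b$. Let $Y_i$ be $L_{\theta^i}(p)$ rounded to a multiple of $bh$.

Given $Q$ and $o^1$, the ball $\zeta$ determines $(X_1,Y_1)$ up to $O(1)$ choices, by \eqref{eq:L}. Also $Q_0$ and $o^1$ determine $X_1$ up to $O(1)$ choices. Hence
\[
\Ent(\zeta\mid Q,o^1)\ge\Ent(X_1\mid Q,o^1)+\Ent(Y_1\mid Q_0,o^1)-O(1).
\]

By Lemma~\ref{lem:dir},
\begin{equation}\label{eq:frost}
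\text{$\mu_Q$ gives mass $O(\rho^{\kappa_0})$ to any arc of directions of length $\rho\ge h$.}
\end{equation}
So, outside an event of probability $O(b^{\omega'})$, the three angles are $b^{10\omega'/\kappa_0}$-separated. In that case $\xi_{\theta^1},\xi_{\theta^2},\xi_{\theta^3}$ form a basis of $p_Q^\perp$ with condition number $b^{-O(\omega')}$.

The projection of $\cP\cap Q$ to $p_Q^\perp$ is bi-Lipschitz. Consider the three coordinates of the projection of $p$ in the above basis, rounded to multiples of $b$. Together they determine $Q_0$ up to $O(1)$ choices, and $X_i$ determines all but the $i$-th up to $b^{-O(\omega')}$ choices. Apply Shearer's inequality conditionally on $Q,o^1,o^2,o^3$. With \eqref{eq:info} and symmetry, it gives
\[
\Ent(X_1\mid Q,o^1)\ge\tfrac23\log(N_0/N_{-1})-O(\omega'\ell).
\]
Likewise $Y_1,Y_2,Y_3$ determine $Q_I$ up to $b^{-O(\omega')}$ choices, so
\begin{equation}\label{eq:sub}
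\Ent(Y_1\mid Q_0,o^1)\ge\tfrac13\log(N_I/N_0)-O(\omega'\ell).
\end{equation}
Combining the bound for $X_1$ with \eqref{eq:upper}, we obtain
\begin{equation}\label{eq:total}
\log|B|_b\ge\tfrac13\log N_{-1}+\tfrac23\log N_0+\Ent(Y_1\mid Q_0,o^1)-O(\omega'\ell).
\end{equation}

\subsubsection*{The gain}
Suppose first that $N_0\ge b^{-\alpha}h^{-\eps_1/4}$. Then \eqref{eq:Nj}, \eqref{eq:sub} and \eqref{eq:total} give
\begin{equation}\label{eq:gain}
\log|B|_b\ge\alpha\ell+\eps_1\tau/12-O(\omega'\ell).
\end{equation}

Now suppose that $N_0<b^{-\alpha}h^{-\eps_1/4}$. For each value of $Q_0$, project $E\cap Q_0$ to $p_Q^\perp$ and rescale it by a factor $\asymp1/b$ into the unit ball. By \eqref{eq:Nj}, the resulting set has $h$-covering number $\asymp N_I/N_0\gg h^{-\alpha+\eps_1/4}$. A ball of radius $h^{j/I}$ contains a proportion $\ll N_0/N_j\ll h^{-\eps_1/4}h^{\alpha j/I}$ of it. Passing to arbitrary radii costs at most a factor $h^{-3/I}\le h^{-\eps_1/4}$.

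The normalization $\bar\mu_Q$ of $\mu_Q$ induces a measure on the functionals $L_\theta$. By \eqref{eq:arcs} and \eqref{eq:frost}, it satisfies the last hypothesis of Theorem~\ref{thm:proj} when $\omega'$ is small. So the theorem applies.

Let $S(Q_0,o^1)$ be the set of values of $Y_1$ having conditional probability at least $h^{\alpha/3+\eps_1/2}$. It has at most $h^{-\alpha/3-\eps_1/2}$ elements. If $o^1$ were drawn from $\bar\mu_Q$ without regard to $p$, Theorem~\ref{thm:proj} and the regularity of $E$ would bound the probability of $Y_1\in S(Q_0,o^1)$ by $O(h^{\eps_1})$. Its true probability is therefore $O(b^{-3\omega'}h^{\eps_1})$, which tends to $0$ with $b$. It follows that
\[
\Ent(Y_1\mid Q_0,o^1)\ge(\alpha/3+\eps_1/4)\tau.
\]
With \eqref{eq:Nj} and \eqref{eq:total}, this gives \eqref{eq:gain} again.

Finally, $\tau\ge\lambda\ell/(4C_2)-1$. For small $\omega'$, the bound \eqref{eq:gain} contradicts $\log|B|_b\le(\alpha+\eps)\ell$.
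\end{proof}

\section{A closing lemma}\label{sec:closing}
Here we use that the entries of $\Gamma$ are algebraic.

\begin{prop}\label{prop:closing}
There are $c_1,D_1>0$ such that the following holds for all large $n$ and all $T\ge e^n$. If $o\in\cN_0\cap V_0(p)$, then one of the following is true.
\begin{enumerate}
\item Among the sheets $(o',p)$ with $d(o,o')\le nR$, there are $\lfloor e^{c_1n}\rfloor$ at mutual distances at least $T^{-D_1}$.
\item There is $p'\in\cP$ with $\|p-p'\|_o\ll T^{-2}$ which is fixed by non-commuting $\gamma_1,\gamma_2\in\Gamma$ with $d(o,\gamma_io)\le4nR$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:kernel}(1), the walk from $o$ can reach $\gg e^{2c_1n}$ points at time $n$, for some $c_1>0$. If (1) fails, then $\gg e^{c_1n}$ of these points give sheets in one ball of radius $T^{-D_1}$. Fix one of them, $o'$. The others are $\gamma o'$, where
\[
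d(o',\gamma o')\le2nR,\qquad\|\gamma^{-1}p-p\|_{o'}\le2T^{-D_1}.
\]
These elements are too many to lie in a cyclic group. So two of them, $\gamma_1$ and $\gamma_2$, do not commute.

They satisfy $d(o,\gamma_io)\le4nR$. By convex cocompactness they have word length $O(n)$, so their entries lie in a fixed number field and have height $e^{O(n)}$. Consider the linear map
\[
v\mapsto(\gamma_1^{-1}v-v,\ \gamma_2^{-1}v-v).
\]
By Liouville's inequality its nonzero minors, and hence its nonzero singular values, are at least $e^{-O(n)}$. Thus $p$ is within $e^{O(n)}T^{-D_1}$ of its kernel. For large $D_1$ this is at most $T^{-2}$. Normalizing the nearest kernel vector gives $p'$.
\end{proof}

\section{A Margulis inequality and the initial dimension}\label{sec:marg}
For a probability measure $\nu$ on $\cS$ put
\[
\col(\nu,r)=\sum_{o\in\cN_0}\nu_o\otimes\nu_o\{(p,p'):\|p-p'\|_o\le r\}.
\]
The next lemma plays the role of the contraction inequality for the Margulis functions of~\cite{EMM,LM}.

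\begin{lemma}\label{lem:marg}
There is $C_3\ge1$ such that for every $n\ge1$ there is $\rho_n>0$ with
\[
\col(\nu\Pi^n,r)\le C_3\col(\nu,4re^{-\lambda_1n})+C_3e^{-\lambda_1n}\col(\nu,4re^{Rn})
\]
for all $\nu$ and all $r\le\rho_n$.
\end{lemma}
\begin{proof}
For $o'\in\cN_0$, take a maximal $r$-separated subset of $\cS_{o'}$, and let $B$ range over the balls of radius $2r$ about its points. These balls have bounded overlap, and
\[
\col(\nu\Pi^n,r)\le\sum_{o'}\sum_B(\nu\Pi^n)_{o'}(B)^2.
\]

Let $a_o$ be the supremum of $k_p^n(o,o')$ over $p\in B\cap\cS_o$, or $0$ if this set is empty. Compare with the centre of $B$, using \eqref{eq:lip} and Lemma~\ref{lem:kernel}(2). For $\rho_n$ small this gives $\sum_oa_o\ll1$. By Cauchy--Schwarz,
\[
(\nu\Pi^n)_{o'}(B)^2\ll\sum_oa_o\,\nu_o(B)^2.
\]
Summing, unfolding and using \eqref{eq:lip} again, we find that $\col(\nu\Pi^n,r)$ is
\[
\ll\sum_{o\in\cN_0}\iint\sum_{d(o,o')\le nR}\bigl(k_p^n(o,o')+e^{O(n)}r\bigr)1_{\{\|p-p'\|_{o'}\le4r\}}\,d\nu_o(p)\,d\nu_o(p').
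\]
For $\rho_n$ small, the inner sum is always at most $2$. It vanishes unless $\|p-p'\|_o\le4re^{Rn}$. By Lemma~\ref{lem:exp}, it is $O(e^{-\lambda_1n})$ if $\|p-p'\|_o>4re^{-\lambda_1n}$.
\end{proof}

Put $s=\min\{1/2,\ \lambda_1/(2R)\}$.

\begin{prop}\label{prop:init}
Let $\nu$ be the uniform measure on a set $\cF$ as in Proposition~\ref{prop:main}. There are $n_0\ge1$ and $r_0>0$, depending on $M$ and $D$, such that the following holds for large $N$. Put $t_0=n_0\lceil2D\log N/(\lambda_1n_0)\rceil$. For every multiple $t$ of $n_0$ in $[t_0,2t_0]$, the measure $\nu\Pi^t$ is $(s/2,s/8)$-spread at all scales in $[1/N,r_0]$.
\end{prop}
\begin{proof}
Use Lemma~\ref{lem:marg} with $n=n_0$. If $n_0$ is large, the operation on the right side of that lemma multiplies the function $r^s$ by at most $e^{-s\lambda_1n_0/2}$. It multiplies constants by at most $2C_3$.

Initially $\col(\nu,r)\le N^{-1}+(rN^D)^s$. Induction on $j$ gives, for all $r>0$,
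\[
\col(\nu\Pi^{jn_0},r)\le(2C_3)^jN^{-1}+e^{-s\lambda_1jn_0/2}(rN^D)^s+(r/\rho_{n_0})^s;
\]
for $r>\rho_{n_0}$ this is trivial.

Let $t=jn_0\in[t_0,2t_0]$. The middle term is then at most $r^s$. If $n_0$ is a large multiple of $D$, the first term is at most $N^{-1/2}$. So $\col(\nu\Pi^t,r)\ll_Dr^s$ for $r\ge1/N$. If $|E|_r\le r^{-s/2}$, Cauchy--Schwarz gives
\[
\nu\Pi^t(E)^2\le r^{-s/2}\col(\nu\Pi^t,2r)\ll_Dr^{s/2}.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Proof of Proposition~\ref{prop:main}}
Let $\eps$ be given by Proposition~\ref{prop:inc} for $[\alpha_-,\alpha_+]=[s/2,3-\eps_*]$. Put $\alpha_i=s/2+i\eps$, and let $I$ be the first index with $\alpha_I\ge3-\eps_*$. Let $\nu,n_0,t_0$ be as in Proposition~\ref{prop:init}. Put $b=N^{-\sigma}$, where $\sigma>0$ depends only on $M$ and is so small that
\[
2^I\sigma\le1,\qquad 2^I\sigma/C_2\le2/\bigl(\lambda_1(I+1)\bigr).
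\]

We claim that for each $0\le i\le I$ there is $\omega_i>0$ such that, for large $N$, the measure $\nu\Pi^t$ is $(\alpha_i,\omega_i)$-spread at scale $r$ whenever
\[
n_0\mid t,\qquad\Bigl(1+\frac i{I+1}\Bigr)t_0\le t\le2t_0,\qquad b^{2^{I-i}}\le r\le b^{2^{i-I}}.
\]
For $i=0$ this is Proposition~\ref{prop:init}. Suppose it holds for some $i<I$, and let $t,r$ be admissible for $i+1$. Choose a multiple $n$ of $n_0$ between $\log(1/r)/(2C_2)$ and $\log(1/r)/C_2$. Then $n\le t_0/(I+1)$. So the time $t-n$ and all scales in $[r^2,r^{1/2}]$ are admissible for $i$. Proposition~\ref{prop:inc}, applied to $\nu\Pi^{t-n}$, proves the claim for $i+1$.

Let $E$ be the part of the support of $\nu\Pi^{2t_0}$ on which $\chi\ge1/(2K)$. It has mass at least $1/2$, by Lemma~\ref{lem:kernel}(3). The claim for $i=I$ therefore gives $|E|_b\ge b^{-3+\eps_*}$.

Every sheet in $E$ has the form $(o',p)$ with $(o,p)\in\cF$ and $d(o,o')\le2t_0R$. Proposition~\ref{prop:end} now completes the proof, with $\kappa_1=\sigma\eps_*/2$. \qed

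\subsection{Proof of Theorem~\ref{thm:main}}
Lift $x$ to $(z,P_p)$ so that some $o\in\cN_0\cap V_0(p)$ has $d(z,o)=O_\Omega(1)$. Apply Proposition~\ref{prop:closing} with $n=\lfloor\delta\log T/(10R)\rfloor$. Its second alternative gives (2) for large $T$.

In its first alternative, put $N=\lfloor e^{c_1n}\rfloor$ and $D=20RD_1/(c_1\delta)$; we may assume $D\ge1$. For large $T$ we have $N^{-D}\le T^{-D_1}$ and $D\log N\le2D_1\log T$. By Proposition~\ref{prop:main}, every target $(o_*,p_*)$ is approximated within $N^{-\kappa_1}$ by some $\gamma p$ with
\[
d(\gamma o,o_*)\le nR+2A_1D_1\log T.
\]
The remark after Lemma~\ref{lem:semi} gives (1), with $A$ and $\kappa$ independent of $\Omega$ and $\delta$. \qed

\subsection{Proof of Theorem~\ref{thm:arith}}
Let $\hat\Gamma\supset\Gamma$ be the fundamental group of the double. We use~\cite[Lemma~6.2]{LM}. For our cocompact arithmetic lattice $\hat\Gamma$, it says the following. If two non-commuting elements $\gamma_1,\gamma_2\in\hat\Gamma$ preserve a plane through a fixed compact set, then that plane is closed in $\hat\Gamma\backslash\HH^3$ and has area $\ll(\max_i\|\gamma_i^{\pm1}\|)^{C}$.

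Apply Theorem~\ref{thm:main} with a small constant multiple of $\delta$. In case (2), the plane $P'$ is then closed in the double, with area at most $T^\delta$. Its $\hat\Gamma$-translates are locally finite, and hence so are its $\Gamma$-translates. The core embeds in the double, so $\mathsf a(P')\le T^\delta$. \qed

\subsection{Proof of Corollary~\ref{cor}}
The plane of $x$ fills exponentially as soon as, for one value of $\delta$, alternative (2) fails for all large $T$. Fix a bounded set of base points in $\HH^3$.

There are $O(T^{4\delta})$ pairs $\gamma_1,\gamma_2$ as in (2), and each preserves at most one unoriented plane. So the planes satisfying (2) for some parameter in $[T,2T]$ are covered by $O(T^{4\delta})$ balls of radius $O(1/T)$. Those satisfying it for arbitrarily large $T$ thus have Hausdorff dimension at most $4\delta$. Letting $\delta\to0$ proves the first assertion.

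Now let $p$ be algebraic. After squaring the $\gamma_i$ if necessary, (2) gives $\|\gamma_ip-p\|\le T^{-1+O(\delta)}$, and the entries of $\gamma_ip-p$ have height $T^{O_p(\delta)}$. If $\delta$ is small in terms of $p$, Liouville's inequality forces $\gamma_ip=p$ for large $T$. The squares still do not commute, so the stabilizer is not abelian. \qed

\section{Proof of Theorem~\ref{thm:closed}}
Let $P=P_p$, and let $N$ be the number of $\Gamma_P$-orbits in $V_0(p)$. It is finite because $P$ is closed, and positive by Lemma~\ref{lem:semi}. These orbits give $N$ distinct sheets. By Lemma~\ref{lem:surround}, $V(p)$ has $O(N)$ orbits.

\begin{lemma}\label{lem:sep}
There is $D$ depending only on $M$ such that, if $N$ is large, these sheets are $N^{-D}$-separated.
\end{lemma}
\begin{proof}
Let $p'\ne p$ be a $\Gamma$-translate of $p$, let $o\in V_0(p)$, and suppose $r=\|p-p'\|_o$ is small. Put $n=\lfloor R^{-1}\log(\eps_0/(10r))\rfloor$. The walk $k_p$ from $o$ can reach $\gg e^{cn}$ points $o'$ at time $n$. By \eqref{eq:norms} they all lie in $V(p')$.

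The pair of $\Gamma$-orbits of $(o',p)$ and $(o',p')$ takes $O(N^2)$ values. Since $\Gamma$ acts freely on $\cN$, two points with the same value differ by an element fixing both $p$ and $p'$. These elements form a cyclic group, so each value is taken $O(n)$ times. Hence $e^{cn}\ll nN^2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:area}
We have $\mathsf a(P)\ll N$.
\end{lemma}
\begin{proof}
Every point of $P\cap Z'$ is within $\eps_0$ of $V_0(p)$. So $\Gamma_P\backslash(P\cap Z')$ has area $O(N)$.

The rest of $P\cap Z$ is the disjoint union of the sets $\{z\in P:0\le\ip z{f_j}<\sinh2\eta\}$. On $P$ the function $\ip z{f_j}$ is positive somewhere, so it equals $a\cosh r$, $ae^r$ or $a\sinh r$ with $a>0$. Here $r$ is, respectively, the distance to a point, a Busemann function, or the signed distance to a geodesic. Along the gradient lines of $r$, the area element is proportional to $\phi(r)=\sinh r$, $e^r$ or $\cosh r$.

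The $j$-th set, if nonempty, is given by $r<r_j$, with $r\ge0$ in the first and third cases. The integral of $\phi$ over this range is at most $\phi(r_j)$. Its integral over $[r_j,r_j+\eta]$ is at least $\eta\phi(r_j)$. The collars $\{r_j\le r\le r_j+\eta\}$ are disjoint and lie in $Z'$.

This comparison holds on each gradient line and is $\Gamma_P$-equivariant. So the remaining area is at most $\eta^{-1}$ times that of $\Gamma_P\backslash(P\cap Z')$.
\end{proof}

If $N$ is large, Lemma~\ref{lem:sep} and Proposition~\ref{prop:main} show that the translates of $p$ approximate every target within $N^{-\kappa_1}$. So the tangent planes of $P$ are $O_\Omega(N^{-\kappa_1})$-dense in $\Omega$. For bounded $N$ the same holds after enlarging the constant. Lemma~\ref{lem:area} now gives the theorem with $\kappa=\kappa_1$. \qed

\end{document}
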